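\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Idempotent multipliers on Lie groups and rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$. We prove that a connected Lie group carries a nontrivial idempotent Herz--Schur multiplier of the Schatten class $S_p$ if and only if it maps onto the circle or onto $\PSL_2(\R)$. The symbol is only assumed to be measurable. As a consequence $\mathrm{SU}(2)$ and $\mathrm{SL}_n(\R)$, $n\geq3$, have no nontrivial idempotent Fourier $L^p$-multipliers.
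\end{abstract}

\maketitle

\section{Introduction}
A function $m\in L^\infty(G)$ on a connected Lie group $G$ is called a Herz--Schur $p$-multiplier, written $m\in\M_p(G)$, if an inequality
\begin{equation}\label{eq:schur}
\|m(xy^{-1})K(x,y)\|_{S_p}\leq C\|K(x,y)\|_{S_p}
\end{equation}
holds for the Schatten norms of integral operators on $L^2(G)$. For $G=\R^d$ these are the completely bounded Fourier multipliers of $L^p$ \cite{NR,CS}. If $G$ is unimodular and nonabelian, $\M_p(G)$ contains all bounded Fourier multipliers of the $L^p$ space of the group von Neumann algebra (see Lemma \ref{lem:fourier}). Throughout the paper $1<p<\infty$ and $p\neq2$.

A long-standing problem is to find the idempotent multipliers, that is, the measurable sets $E$ with $\1_E\in\M_p(G)$. In $\R^d$ half-spaces are examples, while balls are not when $d\geq2$, by Fefferman's theorem \cite{Fef}. Parcet, de la Salle and Tablate \cite{PST} extended this theorem to Lie groups: if $E$ is a \emph{domain of class $C^1$}, then $\partial E$ must locally be a coset of a subgroup of codimension one. In particular, simple groups which are not locally isomorphic to $\mathrm{SL}_2(\R)$ have no idempotents with $C^1$ boundary. This leaves open whether such groups have nontrivial idempotents at all. Indeed, already in $\R^d$ many idempotents have nonsmooth boundary, for instance polyhedra and arbitrary unions of Littlewood--Paley rectangles.

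We answer the existence question for every connected Lie group and every $p\neq2$. Let $\n$ be the intersection of all subalgebras of codimension one of the Lie algebra $\g$, with $\n=\g$ if there are none. It is invariant under automorphisms, hence an ideal. Let $N$ be the closure of the corresponding connected normal subgroup.

\begin{theorem}[Existence of idempotents]\label{thm:main}
The idempotents of $\M_p(G)$ are exactly the pullbacks of the idempotents of $\M_p(G/N)$. Moreover the following are equivalent:
\begin{enumerate}
\item[(a)] $\M_p(G)$ contains an idempotent other than $0$ and $1$;
\item[(b)] some $m\in\M_p(G)$ has disconnected essential range;
\item[(c)] there is a continuous homomorphism of $G$ onto $\T$ or onto $\PSL_2(\R)$.
\end{enumerate}
\end{theorem}

Thus on a semisimple group without factors $\mathfrak{sl}_2(\R)$ every bounded Fourier $L^p$-multiplier, completely bounded or not, has connected essential range. If $G$ is compact or nilpotent then $\n=[\g,\g]$, so all idempotents come from the largest abelian quotient. We do not describe the idempotents on $G/N$, a task which contains the Euclidean problem.

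What can be said about the boundary of $E$ when nothing is assumed on it? In $\R^d$, Lebedev and Olevskii \cite{LO} proved that $E$ is open up to a null set. The next result, from which Theorem \ref{thm:main} will follow, extends this to Lie groups and shows in addition that the boundary has many rectifiable pieces. As far as we know, part (ii) is new also for $G=\R^d$.

\begin{theorem}[Local structure]\label{thm:local}
Let $U\subset G$ be open and $E\subset U$ measurable. Suppose that $|m-\1_E|\leq\frac1{32}$ a.e.\ in $U$ for some $m\in\M_p(G)$. Then:
\begin{enumerate}
\item[(i)] $E$ coincides a.e.\ with an open set whose boundary $\Gamma$ in $U$ has measure zero;
\item[(ii)] near each point of a dense, relatively open subset of $\Gamma$, this open set is one side of a Lipschitz graph;
\item[(iii)] for every $X\in\n$, the distributional derivative of $\1_E$ along the flow $g\mapsto\exp(sX)g$ vanishes in $U$.
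\end{enumerate}
\end{theorem}

Parts (i) and (ii) use only that the matrix $\1_E(xy^{-1})$ omits a certain finite pattern. To pass from Lipschitz pieces to (iii) one cannot argue as in \cite{PST}, where the continuity of the normal supplies the continuum of directions needed in Fefferman's construction: the normals of a Lipschitz graph may form a totally disconnected set. We compare dimensions instead. The normals, translated to the identity either from the left or from the right, form a set of dimension less than $1$. On the other hand, where the tangent plane is not a subalgebra, the two translates together determine two coordinates of the point. This argument applies to the jumps of any multiplier.

\begin{theorem}[Jumps of multipliers]\label{thm:jumps}
Let $d=\dim G$ and $m\in\M_p(G)$. At $\Haus^{d-1}$-a.e.\ approximate jump point of $m$, the jump hyperplane, translated to the identity, is a subalgebra of $\g$.
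\end{theorem}

Exponents close to $2$ are the delicate ones. For zonal symbols $\varphi(\langle x,y\rangle)$ on the sphere $\mathbb S^n$, $n\geq2$, Lafforgue and de la Salle \cite{LdlS} showed that boundedness on $S_p$ forces $\varphi$ to be continuous in $(-1,1)$ when $p>2+\frac2{n-1}$. For smaller $p$ the regularity of $\varphi$ is connected with the Kakeya problem \cite{dlS}. Theorem \ref{thm:main} for $\mathrm{SO}(n+1)$ excludes measurable zonal idempotents for all $p\neq2$.

More background can be found in the survey \cite{Par}. The idempotents of Fourier--Stieltjes algebras were classified by Cohen \cite{Coh} and Host \cite{Hos}, and a large family of $L^p$ idempotents on free groups was found by Mei and Ricard \cite{MR}.

\section{Proofs}

\subsection{Notation}
We fix a left Haar measure on $G$ and a Euclidean norm on $\g$, normalized so that $\exp$ has Jacobian $1$ at the origin. We put
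\[
d=\dim G,\qquad B_r=\exp\{|Y|<r\},\qquad \eps=\tfrac1{32}.
\]
Hausdorff measures refer to any Riemannian metric. For $\nu\in\g^*$ let $h_\nu$ be the indicator function of $\{Y\in\g:\nu(Y)>0\}$. A point $g$ is an \emph{approximate jump point} of $m$, with hyperplane $\ker\nu$, if $\nu\neq0$ and $m(g\exp(rY))\to b+(a-b)h_\nu(Y)$ in $L^1_{\mathrm{loc}}(\g)$ as $r\to0$, for some $a\neq b$.

Given a bounded function $M$ on a product of two $\sigma$-finite measure spaces, $\|M\|$ denotes the norm of $K\mapsto MK$ on $S_p$. For $m\in L^\infty(G)$, $\|m\|$ is the best constant in \eqref{eq:schur}. By duality these norms are the same for $p$ and $p'$, so except in Lemma \ref{lem:fourier} we assume $p>2$. We use the following standard facts, see \cite[Section 1]{LdlS}.
\begin{enumerate}
\item[(S1)] $\|M\|$ is invariant under measure class isomorphisms of the two factors, does not increase under restriction to a product of subsets, and is weak* lower semicontinuous. $\M_p(G)$ is a unital algebra, and $\|m\|$ is invariant under complex conjugation, translations, and the passage to $\tilde m(g)=m(g^{-1})$.
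\item[(S2)] If $m$ is continuous, $\|m\|$ is the supremum of the multiplier norms of the finite matrices $[m(x_iy_j^{-1})]$, with distinct $x_i$ and distinct $y_j$ \cite[Theorem 1.19]{LdlS}.
\end{enumerate}
By a \emph{mollification} of $m$ we mean $\varphi*m$, where $\varphi\in C_c(G)$ is a probability density. It is continuous, it is an average of left translates of $m$, and it converges weak* to $m$ as the support of $\varphi$ shrinks to the identity.

In the setting of Theorem \ref{thm:local}, $E_1$ and $E_0$ are the sets of points of $U$ at which $E$ has density $1$ and $0$ respectively. For $k\in\{0,1\}$, $\Omega_k\subset E_k$ is the largest open subset of $U$ in which $\1_E=k$ a.e., and $\Gamma=U\setminus(\Omega_0\cup\Omega_1)$.

\subsection{Preliminary facts}
The first lemma is needed only to apply our theorems to Fourier multipliers. Let $\lambda$ be the left regular representation of a unimodular group $G$, and let $\|\cdot\|_s$ be the $L^s$ norm for the Plancherel trace, which satisfies $\|\lambda(f)\|_2=\|f\|_{L^2}$.

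\begin{lemma}[Fourier multipliers are Schur multipliers]\label{lem:fourier}
Let $G$ be unimodular and nonabelian, and let $m\in L^\infty(G)$. If $\|\lambda(mf)\|_p\leq C\|\lambda(f)\|_p$ for all $f$ in the span of $C_c(G)*C_c(G)$, then $m\in\M_p(G)$.
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty(\g)$ with $\|\phi\|_{L^1}=1$, and write $f^*(g)=\overline{f(g^{-1})}$, both on $G$ and on the additive group $\g$. We show that $\|m\|\leq2C\|\phi\|_{L^2}^2/\|\phi*\phi^*\|_{L^2}^2$. The hypothesis passes to mollifications, so by (S1) and (S2) we may assume that $m$ is continuous and estimate an $n\times n$ matrix $[m(x_iy_j^{-1})]$. The centre $\ker\Ad$ has positive codimension. Hence we may also assume that the points $x_iy_j^{-1}$ are distinct, and that $\Ad_z\neq\mathrm{id}$ for each $z$ of the form $x_i^{-1}x_j$ or $y_i^{-1}y_j$ with $i\neq j$.

For $\zeta\in\g^*$ and small $r>0$, let $\phi_\zeta=e^{i\zeta}\phi$, define $q$ near the identity by $q(\exp Y)=r^{-d}\phi_\zeta(Y/r)$, and let $T=\lambda(q)$. As $r\to0$ the rescaled group law converges to addition, so
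\[
\|q\|_{L^1}\to1,\qquad r^d\|q\|_{L^2}^2\to\|\phi\|_{L^2}^2,\qquad r^d\|q*q^*\|_{L^2}^2\to\|\phi*\phi^*\|_{L^2}^2,
\]
and
\[
\|T^*\lambda(z)T\|_\infty\leq\|q^**q(z^{-1}\cdot z)\|_{L^1}\to\|\phi_\zeta^**(\phi_\zeta\circ\Ad_{z^{-1}})\|_{L^1}.
\]
Let $\zeta$ be a large multiple of a functional fixed by none of the finitely many maps $\Ad_z$. By the Riemann--Lebesgue lemma the last limits are then less than $1/n$. So for small $r$ the rows $(\lambda(x_i)T)_i$ and $(\lambda(y_j)T)_j$ have operator norm at most $\sqrt2$, and
\[
F(a):=\sum_{i,j}a_{ij}\lambda(x_i)TT^*\lambda(y_j)^*
\]
satisfies $\|F(a)\|_\infty\leq2\|a\|_{S_\infty}$. We also have $\|F(a)\|_1\leq\|q\|_{L^2}^2\|a\|_{S_1}$. Indeed it suffices to check this for $a$ of rank one, where it follows from the Cauchy--Schwarz inequality, because the translates of $q$ by the $x_i$ have disjoint supports, and so do those by the $y_j$. Interpolation gives
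\[
\|F(a)\|_p\|F(b)\|_{p'}\leq2\|q\|_{L^2}^2\|a\|_{S_p}\|b\|_{S_{p'}}.
\]
We apply the multiplier to $F(a)$ and pair with $F(b)$. For small $r$, Plancherel's identity yields
\[
\Big|\sum_{i,j}a_{ij}\overline{b_{ij}}\int m(x_igy_j^{-1})|q*q^*(g)|^2dg\Big|\leq2C\|q\|_{L^2}^2\|a\|_{S_p}\|b\|_{S_{p'}}.
\]
It remains to multiply by $r^d$ and let $r\to0$.
\end{proof}

\begin{lemma}[Quotients]\label{lem:quotient}
If $\pi:G\to G'$ is a surjective homomorphism of Lie groups and $f\in L^\infty(G')$, then $\|f\circ\pi\|=\|f\|$.
\end{lemma}

\begin{proof}
We may assume $G'$ nontrivial. For continuous $f$ the claim follows from (S2), since the tuples with distinct images under $\pi$ are dense. In general, a mollification of $f\circ\pi$ has the form $f'\circ\pi$, where $f'$ is continuous and is an average of translates of $f$. Thus $\|f'\|=\|f'\circ\pi\|\leq\min\{\|f\|,\|f\circ\pi\|\}$, and we conclude by lower semicontinuity.
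\end{proof}

From here to the end of Subsection \ref{ss:flows}, $U$, $E$ and $m$ are as in Theorem \ref{thm:local}. The next two lemmas adapt the argument of Lebedev and Olevskii \cite{LO}, with matrices in place of arithmetic progressions. A closely related result, for sets whose translates have finite VC-dimension, is due to Simon \cite{Sim}.

\begin{lemma}[A forbidden pattern]\label{lem:pattern}
There are $n\in\mathbb N$ and $P\in\{0,1\}^{n\times n}$ such that no points $x_1,\dots,x_n,y_1,\dots,y_n\in G$ satisfy $x_iy_j\in E_{P_{ij}}$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $H$ be an $n\times n$ Hadamard matrix, let $P_{ij}=(1+H_{ij})/2$, and suppose that such points exist. The rows of $P$ are distinct and so are its columns, hence the $x_i$ are distinct and so are the $y_j$. For small $r$ we test \eqref{eq:schur} on kernels which are constant on the blocks $x_iB_r\times y_j^{-1}B_r$ and vanish elsewhere. Compressing the result to functions constant on these sets, we see that the matrix
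\[
M_{ij}=\frac1{|B_r|^2}\int_{B_r}\int_{B_r}m(x_iuv^{-1}y_j)\,du\,dv
\]
has multiplier norm at most $\|m\|$. By the definition of $E_0$ and $E_1$ we have $|M_{ij}-P_{ij}|\leq\frac14$ for small $r$. The numbers $(2M_{ij}-1)H_{ij}$ then have real part at least $\frac12$, so they form a matrix of operator norm at least $n/2$. Therefore
\[
n/2\leq(2\|m\|+1)\|H\|_{S_p}=(2\|m\|+1)n^{\frac12+\frac1p},
\]
which fails when $n$ is a large power of $2$.
\end{proof}

\begin{lemma}[The boundary is negligible]\label{lem:null}
We have $|\Gamma|=0$. Consequently $E=\Omega_1$ up to a null set, $\Omega_k=U\setminus\overline{\Omega_{1-k}}$, and $\Gamma=U\cap\partial\Omega_0=U\cap\partial\Omega_1$.
\end{lemma}

\begin{proof}
Let $\Gamma^*$ be the set of points of $\Gamma$ at which $\Gamma$ has density $1$. Each of the sets $E_0,E_1,\Gamma^*$ has density $1$ at all of its points. Suppose that $\Gamma^*$ is not empty. Then there are $x_i,y_j$ with $x_iy_j\in A_{ij}$ for all $i,j$, where initially $A_{ij}=\Gamma^*$: take all the $x_i$ equal to one point of $\Gamma^*$ and all the $y_j$ equal to the identity. We show that the sets $A_{ij}$ can be replaced by $E_{P_{ij}}$ one at a time, which contradicts Lemma \ref{lem:pattern}.

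Let $A_{ab}=\Gamma^*$. Every neighbourhood of $x_ay_b\in\Gamma$ meets both $E_0$ and $E_1$, so for each $r>0$ there is $w\in B_r$ with $x_awy_b\in E_{P_{ab}}$. Let $u_i,v_j$ be independent and uniformly distributed in $B_r$, and set
\[
x_a'=x_awv_b^{-1},\qquad x_i'=x_iu_i\quad(i\neq a),\qquad y_j'=v_jy_j.
\]
Then $x_a'y_b'\in E_{P_{ab}}$. For $(i,j)\neq(a,b)$ we have $x_i'y_j'=x_icv_jy_j$ with $c$ independent of $v_j$. For small $r$ the law of $cv_j$ is supported in $B_{4r}$ and has density at most $1/|B_r|$. Since $A_{ij}$ has density $1$ at $x_iy_j$, the probability that $x_i'y_j'\notin A_{ij}$ tends to $0$ with $r$. So for small $r$ some choice of $u_i,v_j$ preserves all the other conditions.
\end{proof}

\subsection{Monotonicity along flows}\label{ss:flows}
By a \emph{flow} we mean $\Phi_tg=\exp(tX)g$ or $\Phi_tg=g\exp(tX)$, with $X\in\g$. A \emph{$\Phi$-arc} is a compact piece of an orbit, oriented by increasing $t$. We say that $z$ \emph{enters} $\Omega_k$ along $\Phi$ if $\Phi_tz\in\Omega_k$ for all sufficiently small $t>0$.

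\begin{lemma}[One phase is not entered]\label{lem:enter}
Let $\Phi$ be a flow, $Z\subset U$ any set, and $W\subset U$ an open set meeting $Z$. There are $k\in\{0,1\}$ and an open set $W'\subset W$ meeting $Z$ such that no point of $Z\cap W'$ enters $\Omega_k$ along $\Phi$.
\end{lemma}

\begin{proof}
Otherwise, for both values of $k$, the points of $Z$ entering $\Omega_k$ are dense in $Z\cap W$. Suppose that $\Phi_tg=g\exp(tX)$, and start with $W_1=\dots=W_n=W$. For $j=1,\dots,n$ in turn, pick points $z_i\in Z\cap W_i$ entering $\Omega_{P_{ij}}$, and then a single $t_j>0$ such that $\Phi_{t_j}z_i\in\Omega_{P_{ij}}$ for all $i$. Replace $W_i$ by the open set $W_i\cap\Phi_{-t_j}\Omega_{P_{ij}}$, which still meets $Z$. At the end, any $x_i\in W_i$ and $y_j=\exp(t_jX)$ contradict Lemma \ref{lem:pattern}. For flows of the other type, exchange rows and columns.
\end{proof}

For $X\in\g$ let $Z_X\subset\Gamma$ be the support in $U$ of the derivative of $\1_E$ along $g\mapsto\exp(sX)g$. To prove Theorem \ref{thm:local}(iii) we need a Lipschitz piece of $\Gamma$ on which this particular derivative is not zero. We obtain it from the fact that left and right flows commute.

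\begin{proposition}[Lipschitz pieces]\label{prop:lipschitz}
Every open set $W\subset U$ meeting $Z_X$ contains a point of $Z_X$ near which $\Omega_1$ is one side of a Lipschitz graph.
\end{proposition}

\begin{proof}
Write $Z=Z_X$ and $\Phi_sg=\exp(sX)g$. In a small flow box around a point of $U\setminus Z$ the function $\1_E$ does not depend on the flow variable, and so neither do $\Omega_0$ and $\Omega_1$. Hence
\begin{equation}\label{eq:inZ}
z\in U\setminus\Omega_k\ \text{ and }\ \Phi_sz\in\Omega_k\text{ for some arbitrarily small }|s|\quad\Longrightarrow\quad z\in Z.
\end{equation}
Conversely, every neighbourhood of a point of $Z$ contains a $\Phi$-arc with one end in $\Omega_0$ and the other in $\Omega_1$. Otherwise, by Lemma \ref{lem:null} and Fubini's theorem, $\1_E$ would be a.e.\ constant on almost every line of a flow box.

\emph{Step 1.} Using Lemma \ref{lem:enter} we shrink $W$ so that no point of $Z\cap W$ enters $\Omega_k$ along $\Phi$. A $\Phi$-arc in $W$ which ends in $\Omega_k$ is then contained in $\Omega_k$, since its last point outside $\Omega_k$ would enter $\Omega_k$ and lie in $Z$, by \eqref{eq:inZ}. Considering nearby arcs we get the same property for $\overline{\Omega_k}$. By Lemma \ref{lem:null}, a $\Phi$-arc in $W$ which starts in $\Omega_{1-k}$ therefore stays there. Replacing $X$ by $-X$ if necessary, we may assume that
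\begin{equation}\label{eq:invariance}
\Omega_1\text{ is forward invariant and }\Omega_0\text{ is backward invariant along $\Phi$-arcs in }W.
\end{equation}
This remains true when $W$ is shrunk further.

\emph{Step 2.} Let $Y\in\g$ and $\Psi_tg=g\exp(tY)$. We claim that there is an open set $V\subset W$ meeting $Z$ in which the derivative $Y\1_E$ of $\1_E$ along $\Psi$ has a sign.

By Lemma \ref{lem:enter} we may assume that, for a new index $k$, no point of $Z\cap W$ enters $\Omega_k$ along $\Psi$. Take a $\Phi$-arc in $W$ joining $\Omega_0$ and $\Omega_1$. It starts in $\Omega_0$ by \eqref{eq:invariance}, and it passes through $Z$ by \eqref{eq:inZ}. So for suitable $a,b>0$ the open set
\[
V=\{g:\ \Phi_{[-a,b]}g\subset W,\ \Phi_{-a}g\in\Omega_0,\ \Phi_bg\in\Omega_1\}
\]
meets $Z$. Suppose that a $\Psi$-arc in $V$ starts outside $\Omega_k$ and ends in $\Omega_k$. Then there is $w\in V\setminus\Omega_k$ with $\Psi_tw\in V\cap\Omega_k$ for all small $t>0$. If $k=1$, let $s$ be the largest number in $[0,b]$ with $\Phi_sw\notin\Omega_1$. If $k=0$, let $s$ be the smallest number in $[-a,0]$ with $\Phi_sw\notin\Omega_0$. In both cases $\Phi_sw\in Z\cap W$ by \eqref{eq:inZ}, while \eqref{eq:invariance} gives
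\[
\Psi_t\Phi_sw=\Phi_s\Psi_tw\in\Omega_k\qquad\text{for all small }t>0.
\]
This contradicts the choice of $k$. Hence $\1_{\Omega_k}$ is nonincreasing along $\Psi$-arcs in $V$, and the claim follows from Lemma \ref{lem:null}.

\emph{Step 3.} We apply Step 2 successively to the elements of a basis $Y_1,\dots,Y_d$ of $\g$. After changing some signs we obtain $Y_i\1_E\geq0$ for all $i$, near some $z\in Z\cap W$. In the coordinates $\xi\mapsto z\exp(\sum\xi_iY_i)$, on a fixed neighbourhood of $0$, every constant vector field with value in $[1,2]^d$ is a combination of the fields $Y_i$ with smooth positive coefficients. So $\1_E$ is nondecreasing in all directions of an open convex cone. Since $z\in\Gamma$, this means that near $z$ the set $\Omega_1$ is one side of a Lipschitz graph.
\end{proof}

\subsection{The set of normals}
Now $m$ is any element of $\M_p(G)$. We call $g$ a \emph{step} of $m$, with \emph{normal} $\nu_g\in\g^*$, $|\nu_g|=1$, if the set
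\[
\{Y\in\g:\ |m(g\exp Y)-h_{\nu_g}(Y)|>\eps\}
\]
has density $0$ at the origin. The normal is unique because $\eps<\frac12$. We denote by $\Nor(m)$ the set of the normals of all steps of $m$.

The next two lemmas are a version, stable under errors of size $\eps$, of the matrix form of Meyer's lemma in \cite{PST} and of the argument of Fefferman \cite{Fef}.

\begin{lemma}[Simultaneous blowup]\label{lem:blowup}
Let $g_1,\dots,g_n$ be distinct steps of $m$, with normals $\nu_j$. There are $m_j\in L^\infty(\g)$ with $|m_j-h_{\nu_j}|\leq\eps$ such that the symbol $M((j,u),v)=m_j(u-v)$ on $(\{1,\dots,n\}\times\g)\times\g$ satisfies $\|M\|\leq\|m\|$.
\end{lemma}

\begin{proof}
Along some sequence $r\to0$, each $m(g_j\exp(r\,\cdot))$ converges weak* to a function $m_j$, and $|m_j-h_{\nu_j}|\leq\eps$ by the definition of a step. Let $u,v$ vary in a fixed ball. For small $r$ the maps $(j,u)\mapsto g_j\exp(ru)$ and $v\mapsto\exp(rv)$ are diffeomorphisms onto their images. So by (S1) the symbols $m(g_j\exp(ru)\exp(-rv))$ have norm at most $\|m\|$. Since $r^{-1}\log(\exp(ru)\exp(-rv))\to u-v$ in $C^1$, a change of variables shows that they converge weak* to $m_j(u-v)$. We conclude by lower semicontinuity, letting the ball grow.
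\end{proof}

\begin{lemma}[No Besicovitch configurations]\label{lem:besicovitch}
There is $\kappa>0$, depending only on $p$ and $\|m\|$, with the following property. Let $w_1,\dots,w_n$ be nonzero multiples of distinct normals $\nu_1,\dots,\nu_n\in\Nor(m)$, and let $R_j\subset\g^*$ be pairwise disjoint parallelepipeds having $w_j$ as an edge vector. Then
\[
\Big|\bigcup_j(R_j+2w_j)\Big|\geq\kappa\sum_j|R_j|.
\]
\end{lemma}

\begin{proof}
Let $R=\bigcup R_j$ and $K=\bigcup(R_j+2w_j)$, and take $m_j$ and $M$ from Lemma \ref{lem:blowup}. Put $\psi_j=(m_j\check\1_{R_j})^\wedge\in L^2(\g^*)$. Outside $R_j$ the function $(h_{\nu_j}\check\1_{R_j})^\wedge$ is $\pm\frac i2$ times the Hilbert transform of $\1_{R_j}$ in the direction $w_j$. On $R_j+2w_j$ its modulus is therefore at least $\frac1{2\pi}\log\frac32>2\eps$. By Plancherel's theorem it differs from $\psi_j$ by at most $\eps|R_j|^{1/2}$ in $L^2$, so
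\begin{equation}\label{eq:lower}
\sum_j\int_K|\psi_j|^2\geq\eps^2|R|.
\end{equation}
Let $C_\psi$ be the convolution with $\check\psi$ on $\g$. For a cube $Q\subset\g$ consider the Hilbert--Schmidt operators
\[
A=(C_{\1_{R_j}}\1_Q)_j,\quad B=(C_{\psi_j}\1_Q)_j:\ L^2(\g)\to L^2(\g)^n,\qquad D=\1_QC_{\1_K}.
\]
The kernel of $B$ is $M$ times the kernel of $A$. As the $R_j$ are disjoint, $A$ is a contraction with $\|A\|_{S_2}^2=|Q||R|$, whence $\|A\|_{S_p}\leq(|Q||R|)^{1/p}$. In the same way $\|D\|_{S_s}\leq(|Q||K|)^{1/s}$, where $\frac1s=\frac12-\frac1p$. By H\"older's inequality,
\[
\frac1{|Q|}\|BD\|_{S_2}^2\leq\|m\|^2|R|^{2/p}|K|^{2/s}.
\]
On the Fourier side the left-hand side equals
\[
\sum_j\iint|\psi_j(\xi)|^2\,\frac{|\hat\1_Q(\xi-\xi')|^2}{|Q|}\,\1_K(\xi')\,d\xi\,d\xi'.
\]
As $Q$ grows, $|\hat\1_Q|^2/|Q|$ is an approximate identity, so this converges to the left-hand side of \eqref{eq:lower}. Hence $|K|\geq(\eps/\|m\|)^s|R|$.
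\end{proof}

We now turn this into a dimension bound. The second step below is a discretized form of Kaufman's proof of Marstrand's projection theorem \cite{Kau}; compare the results of Fraser and Orponen \cite{FO} on the Assouad dimension of projections.

\begin{proposition}[Dimension of the set of normals]\label{prop:dimension}
The upper box dimension of $\Nor(m)$ is strictly less than $1$.
\end{proposition}

\begin{proof}
We may assume $d\geq2$. Call a set $\Lambda\subset\R$ \emph{$\eta$-porous} if every interval $I$ contains an interval of length $\eta|I|$ disjoint from $\Lambda$.

\emph{Step 1.} We claim that there is $\eta\in(0,\frac13)$ such that, for all $Y_1,Y_2\in\g$, the set
\[
\Lambda=\{\nu(Y_2)/\nu(Y_1):\ \nu\in\Nor(m),\ \nu(Y_1)\neq0\}
\]
is $\eta$-porous. We may assume that $Y_1,Y_2$ are independent, since otherwise $\Lambda$ has at most one point. Replacing $Y_2$ by $aY_1+bY_2$ transforms $\Lambda$ by an arbitrary affine map, so it suffices to treat $I=(0,1)$.

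The Besicovitch construction \cite[Chapter X, \S1, Theorem 1]{Ste} provides finitely many disjoint rectangles $D_j=I_j+[0,1]e_j$ in $\R^2$, where $I_j$ is a segment and $e_j$ a vector, such that
\begin{equation}\label{eq:perron}
\Big|\bigcup_j(D_j+2e_j)\Big|<\kappa\sum_j|D_j|.
\end{equation}
Shrinking them slightly we make their closures disjoint. Then disjointness and \eqref{eq:perron} persist, for parallelograms, under invertible linear maps and under small perturbations of the $e_j$. Hence we can find $\eta>0$ and disjoint intervals $\Delta_j\subset(0,1)$ of length $\eta$ such that a configuration of this kind exists with the slope of each $e_j$ prescribed arbitrarily in $\Delta_j$.

Suppose that $\Lambda$ meets every $\Delta_j$, and choose the slopes in $\Lambda$. Identify $\g^*$ linearly with $\R^2\times\R^{d-2}$, the first two coordinates being $\nu(Y_1)$ and $\nu(Y_2)$. Then the $e_j$ are the projections of multiples $w_j$ of distinct normals. The parallelepipeds
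\[
R_j=(I_j\times[0,L]^{d-2})+[0,1]w_j
\]
are disjoint and have volume $|D_j|L^{d-2}$. Moreover $R_j+2w_j\subset(D_j+2e_j)\times[-c,L+c]^{d-2}$ with $c$ independent of $L$. For large $L$, \eqref{eq:perron} contradicts Lemma \ref{lem:besicovitch}. This proves the claim.

If we cut an interval into $b>2/\eta$ equal parts, one of them misses a given $\eta$-porous set. Iterating, we find $\alpha\in(0,1)$ such that an $\eta$-porous subset of a unit interval is covered by $C\delta^{-\alpha}$ intervals of length $\delta$, for every $\delta\in(0,1)$.

\emph{Step 2.} Fix a basis $Y_1,\dots,Y_d$ of $\g$ and $\beta\in(\alpha,1)$. By symmetry in the indices, it is enough to show that
\[
F=\Big\{\big(\nu(Y_i)/\nu(Y_1)\big)_{i=2}^d:\ \nu\in\Nor(m),\ |\nu(Y_1)|=\max_i|\nu(Y_i)|\Big\}\subset[-1,1]^{d-1}
\]
has upper box dimension at most $\beta$. By Step 1, every affine image of $F$ in $\R$ is $\eta$-porous.

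We claim that there is $J\in\mathbb N$ with the following property. If $\mu$ is a measure carried by a finite subset of $F$ and $Q$ is a dyadic cube, then some dyadic cube $Q'\subset Q$, lying $j$ generations below $Q$ with $1\leq j\leq J$, satisfies
\begin{equation}\label{eq:heavy}
\mu(Q')\geq2^{-j\beta}\mu(Q).
\end{equation}
Suppose that this fails for a given $J$, and put $\delta=2^{-J}$. After restricting to $Q$ and rescaling, $\mu$ is a probability measure on the unit cube with $\mu(B(x,r))\leq Cr^\beta$ for all $r\geq\delta$. For $\theta$ in the unit ball of $\R^{d-1}$ let
\[
I(\theta)=\mu\otimes\mu\big(\{(x,y):|\theta\cdot(x-y)|\leq\delta\}\big).
\]
The covering estimate and the Cauchy--Schwarz inequality give $I(\theta)\geq c\delta^\alpha$. On the other hand, since $\beta<1$,
\[
\int I(\theta)\,d\theta\leq C\iint\min\Big\{1,\frac\delta{|x-y|}\Big\}\,d\mu(x)\,d\mu(y)\leq C\sum_{k\geq0}2^{-k}(2^k\delta)^\beta\leq C\delta^\beta.
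\]
The constants depend only on $d,\eta,\beta$, so this is impossible for large $J$.

Finally, choose one point of $F$ in each dyadic cube of side $2^{-\ell}$ that meets $F$, and let $\mu$ be the counting measure on these points. Starting from a dyadic cube $Q$ of side $1$ and iterating \eqref{eq:heavy}, we reach a cube of generation between $\ell$ and $\ell+J$, which has measure at most $1$. Thus $\mu(Q)\leq2^{(\ell+J)\beta}$, and $F$ meets at most $C2^{\ell\beta}$ dyadic cubes of side $2^{-\ell}$.
\end{proof}

\begin{proposition}[Steps and subalgebras]\label{prop:subalgebra}
The set of steps $g$ of $m$ for which $\ker\nu_g$ is not a subalgebra is $\Haus^{d-1}$-negligible.
\end{proposition}

\begin{proof}
Fix $g_0\in G$ and a unit covector $\nu_0$ whose kernel is not a subalgebra; in particular $d\geq3$. By second countability, it suffices to find a neighbourhood $O$ of $(g_0,\nu_0)$ such that the set $\Sigma$ of steps with $(g,\nu_g)\in O$ is negligible. We use the chart $g=g_0\exp Y$ and regard $\Sigma$ as a subset of $\g$.

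Since $\tilde m(g^{-1}\exp Y)=m(g\exp(-\Ad_{g^{-1}}Y))$, every step $g$ of $m$ gives a step $g^{-1}$ of $\tilde m$. Its normal is $\rho(g,\nu_g)$, where
\[
\rho(g,\nu)=-\frac{\nu\circ\Ad_{g^{-1}}}{|\nu\circ\Ad_{g^{-1}}|}.
\]
Choose $X_1,X_2\in\ker\nu_0$ with $\nu_0([X_1,X_2])=1$. Evaluating at $X_1$ and $X_2$ we see that the functionals $\nu_0$, $\nu_0([\,\cdot\,,X_1])$ and $\nu_0([\,\cdot\,,X_2])$ are independent. Let $\Pi:\g\to\R^{d-3}$ be a linear map which is injective on their common kernel, and define
\[
\Theta(Y,\nu)=\big(\nu,\ \rho(g_0\exp Y,\nu),\ \Pi Y\big),\qquad Y\in\g,\quad|\nu|=1.
\]
The map $(Y,\nu)\mapsto(\Theta(Y,\nu),\nu_0(Y))$ is an immersion at $(0,\nu_0)$. Indeed, let $(\dot Y,\dot\nu)$ be in the kernel of its differential. Then $\dot\nu=0$, $\Pi\dot Y=0$ and $\nu_0(\dot Y)=0$. As $\Ad_{g^{-1}}=e^{-\ad Y}\Ad_{g_0^{-1}}$, the vanishing of the derivative of $\rho$ means that $\nu_0([\dot Y,\cdot\,])$ is a multiple of $\nu_0$. So it vanishes at $X_1$ and $X_2$, and $\dot Y=0$. Consequently, if $O$ is small, there is $L\geq1$ such that on $O$
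\begin{equation}\label{eq:immersion}
|Y-Y'|\leq L|\Theta(Y,\nu)-\Theta(Y',\nu')|+L|\nu_0(Y-Y')|.
\end{equation}

We remove the last term by the usual cone argument for jump sets (see for instance \cite{DN}). Let $\theta=1/(4L)$ and $\tau=2^{-d-3}\theta^d$. For $Y\in\Sigma$ let $\omega_Y$ be the normal expressed in the chart and normalized. Thus
\[
A_Y=\{W\in\g:\ |m(g_0\exp W)-h_{\omega_Y}(W-Y)|>\eps\}
\]
has density $0$ at $Y$. Shrinking $O$ we may assume that $|\omega_Y-\nu_0|\leq\theta$ on $\Sigma$. We can write $\Sigma$ as a countable union of sets $\Sigma'$ for each of which there is $r_0\geq2\operatorname{diam}\Sigma'$ such that
\[
|A_Y\cap B(Y,r)|\leq\tau|B(Y,r)|\qquad\text{for all }Y\in\Sigma',\ r\leq r_0.
\]
Let $Y,Y'\in\Sigma'$ and $r=|Y-Y'|>0$. If $|\omega_Y(Y'-Y)|\geq\theta r$, then $h_{\omega_Y}(\,\cdot-Y)$ is constant on $B(Y',\theta r)\subset B(Y,2r)$, while $h_{\omega_{Y'}}(\,\cdot-Y')$ takes the other value on half of this ball. That half is contained in $A_Y\cup A_{Y'}$, so $\theta^d/2\leq\tau(2^d+\theta^d)$, which is false. Therefore $|\nu_0(Y-Y')|\leq2\theta r$, and the last term in \eqref{eq:immersion} can be absorbed.

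It follows that $\Sigma'$ is a Lipschitz image of a bounded subset of
\[
\Nor(m)\times\Nor(\tilde m)\times\R^{d-3}.
\]
By Proposition \ref{prop:dimension}, applied to $m$ and to $\tilde m$, such a set has upper box dimension strictly less than $1+1+(d-3)=d-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:jumps}}
Let $g$ be an approximate jump point of $m$, with values $a\neq b$. Choose $c_1,c_2\in\mathbb Q+i\mathbb Q$ with $|c_1a+c_2-1|<\eps$ and $|c_1b+c_2|<\eps$. Then $g$ is a step of $c_1m+c_2$, with the same hyperplane. We conclude by applying Proposition \ref{prop:subalgebra} to these countably many multipliers.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:local}}
Part (i) is Lemma \ref{lem:null}. An open set $W\subset U$ meeting $\Gamma$ meets $Z_X$ for some $X\in\g$, since otherwise $\1_E$ would be locally constant in $W$. So (ii) follows from Proposition \ref{prop:lipschitz}.

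For (iii), let $X\in\n$ and suppose that $Z_X$ is not empty. Proposition \ref{prop:lipschitz} gives an open set $V$ meeting $Z_X$ in which $\Omega_1$ is one side of a Lipschitz graph. By Rademacher's theorem, $\Haus^{d-1}$-a.e.\ $g\in\Gamma\cap V$ is a step of $m$, and the tangent plane to $\Gamma$ at $g$ is the left translate of $\ker\nu_g$. By Proposition \ref{prop:subalgebra} we have $\n\subset\ker\nu_g$ for almost all these points. The generator of $g\mapsto\exp(sX)g$ at $g$ is the left translate of $\Ad_{g^{-1}}X\in\n$, so it is tangent to $\Gamma\cap V$ almost everywhere. By the Gauss--Green formula the derivative of $\1_E$ along this flow vanishes in $V$. This contradicts $V\cap Z_X\neq\emptyset$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $|m-\1_E|\leq\eps$ a.e.\ in $G$ for some $m\in\M_p(G)$. The elements $h\in G$ with $\1_E(h\,\cdot)=\1_E$ a.e.\ form a closed subgroup. By Theorem \ref{thm:local}(iii) it contains $\exp\n$, and hence $N$. So $\1_E$ is the pullback of an indicator function on $G/N$. Together with Lemma \ref{lem:quotient}, this proves the first assertion.

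The implication (a)$\Rightarrow$(b) is clear. Assume (b), and split the essential range of $m$ into disjoint nonempty compact sets $K_0$ and $K_1$. By the Stone--Weierstrass theorem, some polynomial in $m$ and $\overline m$ is uniformly within $\eps$ of $\1_E$, where $E=m^{-1}(K_1)$. This polynomial belongs to $\M_p(G)$ and $\1_E$ is not a.e.\ constant, so $N\neq G$ by the previous paragraph.

We now use Lie's classification: if $\mathfrak h\subset\g$ is a subalgebra of codimension one, then the quotient of $\g$ by the largest ideal contained in $\mathfrak h$ is $\R$, the nonabelian two-dimensional algebra, or $\mathfrak{sl}_2(\R)$ \cite{Hof}. If $\mathfrak{sl}_2(\R)$ occurs for some $\mathfrak h$, the adjoint action on this quotient maps $G$ onto $\PSL_2(\R)$. Otherwise $\n$ contains the second derived algebra of $\g$, so $G/N$ is a nontrivial connected solvable Lie group. It then has a nontrivial connected abelian Lie quotient, and therefore maps onto $\T$. This proves (c).

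Assume (c). By Lemma \ref{lem:quotient} we may suppose that $G$ is $\T$ or $\PSL_2(\R)$. In both cases $G$ acts transitively on the circle, identified with $[0,1)$, by orientation preserving diffeomorphisms. We use a variant of the Hilbert transforms in \cite{PST}. Let $E=\{g:g\cdot0\in(0,\frac12)\}$, and put $a(x)=x^{-1}\cdot0$ and $b(x)=x^{-1}\cdot\frac12$. Then $xy^{-1}\in E$ exactly when $a(y)$ lies on the arc from $a(x)$ to $b(x)$, so almost everywhere
\[
\1_E(xy^{-1})=\1_{\{a(y)<b(x)\}}-\1_{\{a(y)<a(x)\}}+\1_{\{b(x)<a(x)\}}.
\]
The last symbol depends only on $x$ and acts as a contraction. The first two are triangular truncations, which are bounded on $S_p$ by Macaev's theorem (see \cite{GK}, and \cite{PST} for the change of variables). Hence $\1_E$ is a nontrivial idempotent of $\M_p(G)$, which is (a).\hfill\qedsymbol

\begin{thebibliography}{99}

\bibitem{CS} M. Caspers and M. de la Salle, \emph{Schur and Fourier multipliers of an amenable group acting on non-commutative $L^p$-spaces}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6997--7013.

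\bibitem{Coh} P. J. Cohen, \emph{On a conjecture of Littlewood and idempotent measures}, Amer. J. Math. \textbf{82} (1960), 191--212.

\bibitem{DN} G. Del Nin, \emph{Rectifiability of the jump set of locally integrable functions}, arXiv:2001.04675.

\bibitem{Fef} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. (2) \textbf{94} (1971), 330--336.

\bibitem{FO} J. M. Fraser and T. Orponen, \emph{The Assouad dimensions of projections of planar sets}, Proc. Lond. Math. Soc. (3) \textbf{114} (2017), 374--398.

\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Theory and applications of Volterra operators in Hilbert space}, American Mathematical Society, 1970.

\bibitem{Hof} K. H. Hofmann, \emph{Lie algebras with subalgebras of co-dimension one}, Illinois J. Math. \textbf{9} (1965), 636--643.

\bibitem{Hos} B. Host, \emph{Le th\'eor\`eme des idempotents dans $B(G)$}, Bull. Soc. Math. France \textbf{114} (1986), 215--223.

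\bibitem{Kau} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem{LdlS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{LO} V. Lebedev and A. Olevskii, \emph{Idempotents of Fourier multiplier algebra}, Geom. Funct. Anal. \textbf{4} (1994), 539--544.

\bibitem{MR} T. Mei and \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{NR} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. \textbf{63} (2011), 1161--1187.

\bibitem{Par} J. Parcet, \emph{The impact of Schur multipliers in harmonic analysis and operator algebras}, arXiv:2510.17732.

\bibitem{PST} J. Parcet, M. de la Salle and E. Tablate, \emph{The local geometry of idempotent Schur multipliers}, Forum Math. Pi \textbf{13} (2025), e14.

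\bibitem{dlS} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{Sim} P. Simon, \emph{VC-sets and generic compact domination}, Israel J. Math. \textbf{218} (2017), 27--41.

\bibitem{Ste} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
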